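\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{thmnonumber}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{\it Remark}
\newtheorem{question}{Question}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Gm}{{\mathbf G}_{\rm m}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Inv}{{\rm Inv}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\et}{{\rm et}}
\newcommand{\ms}{{\mathsf m}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cK}{{\mathcal K}}

\begin{document}

\title[Unramified cohomology of matrix invariants]{On the fourth unramified cohomology\\ of varieties of matrix invariants}
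\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degree four cohomological invariants of central simple algebras of arbitrary degree $n$, over a field of characteristic zero containing the $n$th roots of unity. Modulo constants and multiples of the Brauer class, there is exactly one nonzero invariant if $4$ divides $n$, and none otherwise. As an application, the varieties of semisimple representations of a fixed type of a free associative algebra have no nonconstant unramified cohomology in degrees at most four.
\end{abstract}

\maketitle

\subsection*{1. Introduction}
Let $\PGL_n$ act by simultaneous conjugation on the space ${\rm Mat}_n^m$ of $m$-tuples of $n\times n$ matrices, $m\geqslant 2$. The following theorem of Saltman \cite{Sal85}, \cite{Sal97} shows that the first two cohomological obstructions to rationality of the quotient vanish.

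\begin{thmnonumber}
For every $n$, the unramified cohomology groups of degrees $2$ and $3$ of the field ${\mathbf C}({\rm Mat}_n^m)^{\PGL_n}$ are trivial.
\end{thmnonumber}

The subject of this paper is the next degree, for the quotient and for all of its strata $Q_{m,n}(\tau)$.

For $m\geqslant 3$ these strata have multiply transitive automorphism groups \cite{Rei93}. Popov \cite{Pop14} deduced from this that they are unirational, and asked whether they are rational. A large automorphism group does not by itself force rationality, since some homogeneous spaces of linear algebraic groups are not even stably rational \cite{Pop13}. Those examples are detected by unramified cohomology \cite{CTO89}, so this is the natural place to look for a negative answer.

For the open stratum, Popov's question is the rationality problem for the center of the generic division algebra, which goes back to \cite{Pro67}. Rationality is known for $n\leqslant 4$ \cite{Pro67}, \cite{For79}, \cite{For80}, and was recently obtained for $n=5$ \cite{Bel26}. Stable rationality holds if $n$ divides $420$ \cite{BL91}, \cite{Sch92}, and retract rationality holds if $n$ is square-free \cite{Sal84}. Unramified classes can therefore be expected only when $n$ is divisible by $8$ or by the square of an odd prime.

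Unramified classes are special cohomological invariants of central simple algebras. The invariants of degree at most three are known \cite{Mer16}. In degree four a new invariant appears: for $n=4$, Rost, Serre, and Tignol \cite{RST06} extracted one from the trace form. Further results for algebras of small degree are in \cite{BM09}.

We find all invariants of degree four for every $n$, and deduce that the fourth unramified cohomology of every $Q_{m,n}(\tau)$ vanishes. This does not decide Popov's question. It shows that a negative answer by means of unramified cohomology would need a class of degree at least five.

The proof turns an invariant into a torsion cycle of codimension three on the classifying space, in the spirit of \cite{Mer16}. We bound this torsion by $K$-theory, as Karpenko \cite{Kar98} does for Severi--Brauer varieties. The main task is then to produce enough virtual representations of $\PGL_n$ supported in codimension four. We construct them by pushing forward from products of projective spaces and transferring from subgroups of block matrices.

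\subsection*{2. Definitions and notation}
Throughout, $k$ is a field of characteristic zero with algebraic closure $\bar k$. For a field $F\supseteq k$ and $i\geqslant1$ put
\[
H^i(F):=H^i(F,\Q/\Z(i-1)).
\]
The subgroup $H^i_\nr(F/k)$ consists of the classes whose residues vanish at all discrete valuations of $F$ trivial on $k$.

Let $G$ be a linear algebraic group over $k$. An {\it invariant of degree $i$} of $G$ is a morphism of functors $H^1(F,G)\to H^i(F)$ on fields $F\supseteq k$. These form a group $\Inv^i(G)$; see \cite{GMS03}. An invariant is {\it normalized} if it vanishes on the trivial torsor, and {\it unramified} if all its values are unramified over $k$. If $V$ is a generically free representation of $G$, evaluation at the generic torsor identifies the group of unramified invariants of degree $i$ with $H^i_\nr(k(V)^G/k)$; see \cite{Mer17}.

Torsors under $\PGL_n$ are central simple algebras $A$ of degree $n$. We denote by $[A]$ the Brauer class of $A$, and by $q_A$ the Witt class of the form $y\mapsto{\rm Trd}(y^2)$. The algebra of degree $\binom n2$ with Brauer class $2[A]$ is denoted by $\lambda^2A$. We write $(a_1,a_2)_n$ for symbol algebras and $\langle\!\langle a_1,\dots,a_i\rangle\!\rangle$ for Pfister forms. For the fundamental ideal $I(F)$ of the Witt ring, $e_i\colon I^i(F)\to H^i(F,\Z/2)\subseteq H^i(F)$ is the usual homomorphism, whose kernel is $I^{i+1}(F)$ by \cite{OVV07}.

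Let $k=\bar k$. A point of ${\rm Mat}_n^m/\!\!/\PGL_n$ is a semisimple module $\bigoplus S_i^{\oplus l_i}$ over the free algebra on $m$ generators, with $S_i$ simple and pairwise nonisomorphic. Its {\it type} $\tau$ is the unordered collection of pairs $(l_i,\dim S_i)$. The points of type $\tau$ form an irreducible variety $Q_{m,n}(\tau)$; see \cite{LBP87}.

The representation ring $R(G)$ equals $K_0^G(V)$ for every representation $V$. Let $F^iR(G)$ be the subgroup generated by the classes of equivariant coherent sheaves on representations $V$ with support of codimension at least $i$. This is the {\it geometric filtration}; see \cite{Tot14}. If $G$ acts freely on an open set $U\subseteq V$ whose complement has large codimension, then $R(G)/F^i=K_0(U/G)/F^i$, where the right side carries the filtration by codimension of support. We use the following standard properties; see \cite[Chap.\,15]{Ful98}.
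\begin{enumerate}[\hskip 2mm \rm(F1)]
\item The filtration is multiplicative and compatible with restriction to subgroups. The term $F^1$ is the augmentation ideal. For a representation $E$ we have $\gamma^j(E-\dim E)\in F^j$ and $\lambda_{-1}(E)\in F^{\dim E}$.
\item There is a surjection $\CH^i(U/G)\to F^i/F^{i+1}$ whose kernel is killed by $(i-1)!$. Duality acts on $F^i/F^{i+1}$ as $(-1)^i$.
\item If $G/P$ is projective of dimension $e$, then the Euler characteristic $\pi_*\colon R(P)=K_0^G(G/P)\to R(G)$ maps $F^i$ to $F^{i-e}$.
\end{enumerate}
We put $R_n:=R(\PGL_n)$. This is the ring of symmetric Laurent polynomials of degree $0$ in $x_1,\dots,x_n$. As $\PGL_n$ has no nontrivial characters, $F^1R_n=F^2R_n$.

\subsection*{3. Main results}
We first extend the invariant of \cite{RST06} to all $n$ divisible by $4$.

\begin{lemma}\label{theta}
Let $4$ divide $n$, and let $k$ contain the $n$th roots of unity. For every central simple algebra $A$ of degree $n$ over a field $F\supseteq k$, the class $q_A-\langle2\rangle q_{\lambda^2A}$ lies in $I^4(F)$. The invariant
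\[
\theta(A):=e_4\bigl(q_A-\langle2\rangle q_{\lambda^2A}\bigr)
\]
vanishes on $(a_1,a_2)_n$. On $(a_1,a_2)_{n/2}\otimes(a_3,a_4)_2$ it takes the value $(a_1)\cup(a_2)\cup(a_3)\cup(a_4)$.
\end{lemma}

See Section 4 for the proof.

\begin{theorem}\label{inv}
Let $n\geqslant2$, and let $k$ contain the $n$th roots of unity. Then
\[
\Inv^4(\PGL_n)=H^4(k)\;\oplus\;\bigl(K_2(k)/n\bigr)\cup[A]\;\oplus\;
\begin{cases}(\Z/2)\,\theta&\text{if $4$ divides $n$,}\\ 0&\text{otherwise.}\end{cases}
\]
Every unramified invariant of degree four of $\PGL_n$ is constant.
\end{theorem}

This is proved in Section 9. In particular:

\begin{corollary}
Let $k=\bar k$. The group $\Inv^4(\PGL_n)$ has order $2$ if $4$ divides $n$, and is trivial otherwise. For every $n$, the center of the generic division algebra of degree $n$ has trivial fourth unramified cohomology.
\end{corollary}

\begin{theorem}\label{strata}
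Let $k=\bar k$ and let $Q=Q_{m,n}(\tau)$, where $m\geqslant2$ and $n$, $\tau$ are arbitrary. Then, for every field $F\supseteq k$,
\[
H^i_\nr(F(Q)/F)=H^i(F)\quad\text{for all } i\leqslant4.
\]
\end{theorem}

This is proved in Section 10. Both theorems rest on the following computation, carried out in Sections 6--8.

\begin{theorem}\label{ring}
Let $n=p^r$ with $p$ prime and $r\geqslant1$, and let $k$ contain the $n$th roots of unity. Then the module $M:=(F^1R_n/F^4R_n)\otimes\Z_{(p)}$ is isomorphic to
\begin{enumerate}[\hskip 2mm \rm(i)]
\item $\Z_{(2)}$ if $n=2$;
\item $\Z_{(p)}^2$ if $p$ is odd;
\item $\Z_{(2)}^2\oplus\Z/2$ if $p=2$ and $n\geqslant4$.
\end{enumerate}
\end{theorem}

\begin{question}
Does $H^i_\nr({\mathbf C}({\rm Mat}_n^m)^{\PGL_n}/{\mathbf C})$ vanish for all $i\geqslant5$?
\end{question}

\subsection*{4. Proof of Lemma \ref{theta}}
Since $-1$ is a square in $k$, we have $2=0$ in the Witt ring of $F$. Trace forms are multiplicative under tensor products, and the trace form of ${\rm Mat}_l$ has class $l\langle1\rangle$. For even $l$, the standard monomial basis of $(a_1,a_2)_l$ shows that its trace form has class $\langle l\rangle\langle\!\langle a_1,a_2\rangle\!\rangle$.

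Put $w(A):=q_A-\langle2\rangle q_{\lambda^2A}$. Both forms have even dimension, so $w(A)\in I(F)$. If $A=(a_1,a_2)_n$, then $\lambda^2A={\rm Mat}_{n-1}\otimes(a_1,a_2)_{n/2}$, whence $w(A)=0$.

The normalized invariants of $\PGL_n$ of degrees $1$, $2$, $3$ form the groups $0$, $(\Z/n)[A]$, and $(k^\times/k^{\times n})\cup[A]$; see \cite[\S31]{KMRT98} and \cite{Mer16}. So an invariant of degree at most three is determined by its value on $(a_1,a_2)_n$ over the rational function field $k(a_1,a_2)$. Applying this successively to $e_1(w)$, $e_2(w)$, $e_3(w)$, we get $w(A)\in I^4(F)$ for all $A$.

If $A=(a_1,a_2)_{n/2}\otimes(a_3,a_4)_2$, then $\lambda^2A={\rm Mat}_{2(n-1)}\otimes(a_1,a_2)_{n/4}$. Hence $q_{\lambda^2A}=0$ and $w(A)=\langle n\rangle\langle\!\langle a_1,a_2,a_3,a_4\rangle\!\rangle$.\quad$\square$

\subsection*{5. Invariants and cycles}
In this section $n=p^r$, the field $k$ contains a primitive $n$th root of unity $\zeta$, and all abelian groups are tensored with $\Z_{(p)}$. With Theorem \ref{strata} in view, we fix a field extension $K/k$ of finite degree $d$ and consider the Weil restriction
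\[
G:={\rm Res}_{K/k}\PGL_n .
\]
Only the case $K=k$ is needed for Theorems \ref{inv} and \ref{ring}. A $G$-torsor over $F$ is an Azumaya algebra $A$ of degree $n$ over $K\otimes_kF$. We call an invariant {\it decomposable} if it has the form
\[
A\mapsto u_0+\cor_{K\otimes F/F}(\kappa\cup[A]),\qquad u_0\in H^4(k),\ \kappa\in K_2(K).
\]

Take $X_0=U/\PGL_n$ as in Section 2, and put $X:={\rm Res}_{K/k}(X_0)_K$. Then $X$ is a quotient of the same kind for $G$, and $X_{\bar k}=(X_0)_{\bar k}^d$. For a class $y$ on $(X_0)_K$, let $\cor(y)$ be obtained by pulling $y$ back to $X_K$ and pushing it forward to $X$. Let $\beta\in H^2(X_0,\mu_n)$ be the class of the universal algebra, and let $c\in\CH^2(X_0)$ be the second Chern class of the adjoint representation.

The integral cohomology groups of $B\PGL_n({\mathbf C})$ in degrees $0,\dots,5$ are $\Z,0,0,\Z/n,\Z,0$; see \cite{AW14}. The restriction of $c$ to the diagonal torus is $-\sum_{i<j}(y_i-y_j)^2$. It is not divisible by $p$, so $c$ is a $p$-local generator in degree four. Omitting Tate twists, the K\"unneth formula gives $H^1(X_{\bar k},\Q/\Z)=H^3(X_{\bar k},\Q/\Z)=0$ and
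\begin{equation}\label{geom}
\begin{split}
H^2(X_{\bar k},\Q/\Z)&=\textstyle\bigoplus_i(\Z/n)\beta_i,\\
H^4(X_{\bar k},\Q/\Z)&=\textstyle\bigoplus_i(\Q/\Z)c_i\oplus\bigoplus_{i<j}(\Z/n)\beta_i\beta_j .
\end{split}
\end{equation}
Consider the Hochschild--Serre spectral sequence for $H^*(X,\Q/\Z(j))$. By Shapiro's lemma, $E_2^{s,2}=H^s(K,\mu_n^{\otimes(j-1)})$, and the classes $c_i$ contribute a direct summand $H^s(K,\Q/\Z(j-2))$ to $E_2^{s,4}$. An element $y$ of these groups is represented on $X$ by $\cor(y\cup\beta)$ and $\cor(y\cup c)$, respectively.

Over a splitting field, the rational motivic cohomology of $BG$ is the Weyl-invariant part of that of the classifying space of a maximal torus. Hence
\begin{equation}\label{rat}
H^3(X,\Q(2))=0,\qquad H^5(X,\Q(3))=\cor(K^\times\cup c)\otimes\Q .
\end{equation}

By \cite{Voe11}, the map from motivic to \'etale motivic cohomology of weight $j$ is bijective in degrees at most $j+1$ and injective in degree $j+2$. The first nonzero cohomology sheaf of its cone is the Zariski sheaf ${\mathcal H}^{j+1}(\Q/\Z(j))$, in degree $j+2$. For $j=3$ the global sections of this sheaf on $X$ form $\Inv^4(G)$, by a theorem of Totaro \cite[Part 1, App.\,C]{GMS03}. We obtain the well-known exact sequence (cf.\ \cite{Kah12})
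\begin{equation}\label{seq}
H^5_\et(X,\Z(3))\longrightarrow\Inv^4(G)\overset{z}{\longrightarrow}\CH^3(X).
\end{equation}
The map $z$ commutes with extension of $k$ and restriction to subgroups. We denote by $\bar z(u)$ the image of $z(u)$ in $F^3R(G)/F^4R(G)$. It is a torsion element.

\begin{lemma}\label{etale}
\
\begin{enumerate}[\hskip 2mm \rm(i)]
\item The group $\CH^2(X_0)$ is torsion free.
\item The group $H^1(X,\cK_2)$ is generated by the Bockstein $\xi$ of $\cor(\zeta\cup\beta)$.
\item Let $u\in\Inv^4(G)$ and $z(u)=0$. If $K=k$, or if $u$ vanishes over $\bar k$, then $u$ is decomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): The group $\CH^2(X_0)$ embeds in $H^4_\et(X_0,\Z(2))$, whose torsion is the image of
\[
H^3(X_0,\Q/\Z(2))=H^3(k)\oplus H^1(k,\mu_n)\cup\beta .
\]
Evaluation on $(a_1,a_2)_n$ shows that no nonzero element of this group vanishes at the generic point. Classes of cycles of positive codimension do vanish there.

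(ii): We have $H^1(X,\cK_2)=H^3(X,\Z(2))=H^3_\et(X,\Z(2))$. By \eqref{rat} this group is torsion, so it is a quotient of
\[
H^2(X,\Q/\Z(2))=H^2(k,\Q/\Z(2))\oplus\cor(\mu_n\cup\beta).
\]
The first summand maps to zero because $H^3(k,\Z(2))=0$.

(iii): Put $N:=H^5_\et(X,\Z(3))$. By \eqref{rat}, the quotient of $N$ by the sum $N_{\rm tors}+\cor(K^\times\cup c)$ is torsion. It is therefore isomorphic to the kernel of
\[
K^\times\otimes\Q/\Z\longrightarrow N\otimes\Q/\Z\subseteq H^5(X,\Q/\Z(3)).
\]
The source is the summand $H^1(K,\Q/\Z(1))$ of $E_2^{1,4}$, and no differential arrives at that term. So the kernel is zero.

Multiples of $c$ vanish at the generic point. Thus, by \eqref{seq}, $u$ comes from $N_{\rm tors}$, hence from a class $\tilde u\in H^4(X,\Q/\Z(3))$. The image of $\tilde u$ in \eqref{geom} has no terms $\beta_i\beta_j$. For $K=k$ there are no such terms, and if $u$ vanishes over $\bar k$ we see this by evaluating on $d$ symbol algebras in independent variables. By the spectral sequence, $\tilde u$ is the sum of a constant, a class $\cor(y\cup c)$, and a class $\cor(\kappa\cup\beta)$ with $\kappa\in H^2(K,\mu_n^{\otimes2})=K_2(K)/n$.
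\end{proof}

\begin{lemma}\label{bgq}
If $u\in\Inv^4(G)$ and $\bar z(u)=0$, then $z(u)=0$.
\end{lemma}

\begin{proof}
By (F2) we may assume $p=2$. For a smooth variety $Y$, the kernel of $\CH^3(Y)\to F^3K_0(Y)/F^4K_0(Y)$ is the image of the differential
\[
d_2\colon H^1(Y,\cK_2)\to\CH^3(Y)
\]
of the Brown--Gersten--Quillen spectral sequence \cite{Qui73}. Indeed, the only other differential with this target starts at the group of units, and units lift to $K_1(Y)$. For $Y=X$ the kernel is killed by $2$ and is generated by $d_2\xi$, by Lemma \ref{etale}(ii). So it suffices to show $z(u)\neq d_2\xi$.

Extend scalars to $\bar k$. Let $E\cong\mu_n\times\mu_n$ be the subgroup of the first factor $\PGL_n$ whose torsors give the symbol algebras. Then $\Inv^4(E)=0$, since $E$ has a versal torsor over a field of transcendence degree two. Hence $z(u)$ restricts to zero on $BE$.

On the other hand, $\beta$ restricts to a generator of $H^2(E,\Q/\Z)=\Z/n$. As in Lemma \ref{etale}(ii), $\xi$ then restricts to a generator of $H^1(BE,\cK_2)$. So $d_2\xi$ restricts to a generator of the kernel of $\CH^3(BE)\to F^3R(E)/F^4R(E)$. This kernel is nonzero. To see it, let $1+s$ and $1+t$ be the two basic characters of $E$. Then
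\[
0=t\bigl((1+s)^n-1\bigr)-s\bigl((1+t)^n-1\bigr)\equiv\textstyle\binom n2(s^2t-st^2)\pmod{F^4},
\]
whereas $\binom n2(y_1^2y_2-y_1y_2^2)\neq0$ in $\CH^*(BE)=\Z[y_1,y_2]/(ny_1,ny_2)$.
\end{proof}

\subsection*{6. Transfers}
Let $T$ be the diagonal torus of $\PGL_n$. We need a form of the Becker--Gottlieb transfer that respects the geometric filtration. The use of a compactification for such a purpose follows an argument of Totaro for Chow rings; see \cite{Vez00}.

\begin{lemma}\label{transfer}
Let $H$ be a closed subgroup of $\PGL_n$ containing $T$, and let $W_H:=N_H(T)/T\subseteq S_n$. If $\varphi\in F^iR(H)$, then
\[
\Tr_H\varphi:=\sum_{\sigma\in S_n/W_H}\sigma(\varphi|_T)
\]
lies in $F^iR_n$.
\end{lemma}

\begin{proof}
Choose a smooth projective equivariant compactification $Y$ of $\PGL_n/H$ whose boundary $D$ is a simple normal crossings divisor. The equivariant class $\varepsilon:=\lambda_{-1}(\Omega^1_Y(\log D))$ has filtration at least $\dim Y$. It restricts to zero on each component of $D$, because the residue gives a trivial quotient line bundle there.

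View $\varphi$ as an equivariant class on $(\PGL_n/H)\times V$, where $V$ is a large representation of $\PGL_n$. Extending sheaves, we extend it to a class $\tilde\varphi$ of filtration at least $i$ on $Y\times V$. The push-forward of $\varepsilon\tilde\varphi$ to $V$ then lies in $F^iR_n$.

We compute its character by the localization formula for $T$. The components of $Y^T$ contained in $D$ contribute zero. The other components are the points of $(\PGL_n/H)^T=S_n/W_H$. At such a point $\varepsilon$ cancels the denominator of the formula, and the contribution is $\sigma(\varphi|_T)$.
\end{proof}

\subsection*{7. Levels}
In this section and the next, $n=p^r$. Let $N>1$ be a power of $p$.

The ring $R_N$ has a basis of monomial symmetric functions $\ms_\chi$, where $\chi\in\Z^N$ has sum zero and is taken up to permutation. We omit zero entries when writing $\chi$. The {\it level} of $\chi$, and of $\ms_\chi$, is the largest power of $p$ dividing the multiplicities of all entries of $\chi$. Only $\ms_0=1$ has level $N$.

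Let $\cS_N$ be the ring of Laurent polynomials of degree $0$ in $x_1,\dots,x_N$ that are symmetric in $x_2,\dots,x_N$. It is the representation ring of $(\GL_1\times\GL_{N-1})/\Gm$. The transfer for this subgroup is denoted simply by $\Tr\colon\cS_N\to R_N$. Let $\gamma_j$ be the $j$th elementary symmetric function of the elements
\[
t_i:=x_i/x_1-1,\qquad i=2,\dots,N.
\]
Then $\cS_N=\Z[\gamma_1,\dots,\gamma_{N-1},\delta^{-1}]$ with $\delta:=1+\gamma_1+\dots+\gamma_{N-1}$. Give $\gamma_j$ weight $j$, and let $\Phi^j$ be the ideal generated by the monomials of weight at least $j$. By (F1) and Lemma \ref{transfer},
\begin{equation}\label{trphi}
\Tr\Phi^j\subseteq F^jR_N .
\end{equation}

Suppose the entry $a$ occurs $l$ times in $\chi$. The sum of those monomials of $\ms_\chi$ in which $x_1$ has exponent $a$ has transfer $l\,\ms_\chi$. Such sums form a basis of $\cS_N$. Consequently,
\begin{equation}\label{levelone}
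\text{modulo $p$, the group $\Tr\cS_N$ is the span of the $\ms_\chi$ of level $1$.}
\end{equation}

Now let $h$ be a power of $p$ with $1<h<n$. Split $\{1,\dots,n\}$ into $n/h$ consecutive {\it blocks} of size $h$. Let $\rho_h$ be the following operation: set all variables of the $i$th block equal to $z_i$, and reduce modulo $p$. Put $w_i:=z_i^h$. The $p$-group $C=(\Z/h)^{n/h}$ of cyclic shifts within the blocks does not change the result. So, in a sum whose terms are permuted by $C$, only the fixed terms contribute. We use this in two ways.
\begin{enumerate}[\hskip 2mm \rm(a)]
\item If $\chi$ has level less than $h$, then $\rho_h(\ms_\chi)=0$. Otherwise $\rho_h(\ms_\chi)=\ms_{\chi'}(w)$, where $\chi'$ is obtained by dividing all multiplicities by $h$. Thus $\rho_h$ maps $R_n$ onto $R_{n/h}/p$ and divides levels by $h$.
\item Suppose the terms of a transfer are indexed by configurations of disjoint $h$-element subsets. Then only configurations made of blocks contribute. Indeed, let $B$ be a member of a fixed configuration, and suppose $B$ is not a block. A shift in a single block fixes some element of $B$, so it preserves $B$. Hence $B$ is stable under $C$, which is absurd.
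\end{enumerate}

We also need the push-forward along $\PP^{h-1}$, the variety of lines in the standard representation of $\GL_h$. It sends the character $x_1^{-a}$ to the Euler characteristic of ${\mathcal O}(a)$, whose value at the scalar matrix $z$ is $\binom{a+h-1}{h-1}z^{-a}$. By Lucas' theorem,
\begin{equation}\label{lucas}
\textstyle\binom{a+h-1}{h-1}\equiv1\pmod p\qquad\text{for all } a\in h\Z .
\end{equation}

\begin{lemma}\label{lift}
Let $j\geqslant1$ and $\psi\in\Phi^j\subseteq\cS_{n/h}$. There exists $f\in F^{(j-1)h+1}R_n$ such that $\rho_h(f)=\Tr\psi$ in $R_{n/h}/p$.
\end{lemma}

\begin{proof}
We may assume $\psi=\delta^{b}\prod_s\gamma_{j_s}$ with $b\in\Z$ and $\sum j_s\geqslant j$. Let $H=(\GL_h\times\GL_{n-h})/\Gm$, and let $P\subset H$ be the stabilizer of the first coordinate line. Let $E$ be the representation of $P$ with character $\sum_{i>h}x_i/x_1$. By (F1),
\[
\varphi:=(\det E)^b\prod_s\gamma^{hj_s}(E-\dim E)\in F^{hj}R(P).
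\]
As $H/P=\PP^{h-1}$, property (F3) and Lemma \ref{transfer} give
\[
f:=\Tr_H\pi_*\varphi\in F^{hj-h+1}R_n .
\]

Make the substitution in all blocks but the first. Modulo $p$, the generating function of the classes $\gamma^i(E-\dim E)$, in a variable $u$, becomes
\[
\prod_{i\geqslant2}\bigl(1+u(z_i/x_1-1)\bigr)^h=\prod_{i\geqslant2}\bigl(1+u^h(w_i/x_1^h-1)\bigr).
\]
So $\varphi$ becomes $\psi(x_1^h,w_2,\dots,w_{n/h})$. By \eqref{lucas}, $\rho_h(\pi_*\varphi)=\psi(w)$. Now (b) gives $\rho_h(f)=\Tr\psi$.
\end{proof}

For $p=2$, Lemma \ref{lift} misses one class at each level. The next construction supplies it at all levels from $4$ on.

\begin{lemma}\label{four}
Let $p=2$, $h\geqslant2$, and $4h\leqslant n$. There exists $f\in F^4R_n$ such that $\rho_{2h}(f)=\ms_{(1,-1)}$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset S_4$ be the stabilizer of the partition $\{\{1,2\},\{3,4\}\}$. Put
\[
H:=\bigl((\GL_h^4\rtimes\Gamma)\times\GL_{n-4h}\bigr)/\Gm ,
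\]
where $\Gamma$ permutes the first four blocks. Let $L_1,\dots,L_4$ be the first coordinate lines of these blocks, and let $P\subset H$ be the stabilizer of the set $\{L_1,\dots,L_4\}$. Then $H/P=(\PP^{h-1})^4$. The group $P$ acts on the eight-dimensional space
\[
E:=\bigoplus_{i=1,2;\ j=3,4}\bigl(L_i\otimes L_j^{-1}\oplus L_j\otimes L_i^{-1}\bigr).
\]
By (F1), $\varphi:=\lambda_{-1}(E)^{h/2}$ lies in $F^{4h}R(P)$. Since $\dim H/P=4h-4$, the element $f:=\Tr_H\pi_*\varphi$ lies in $F^4R_n$.

Modulo $2$, the character of $\varphi$ is
\[
\prod_{i,j}\Bigl(\frac{L_i}{L_j}+\frac{L_j}{L_i}\Bigr)^{h/2}
=\Bigl(\frac{L_3L_4}{L_1L_2}\Bigr)^{h}\prod_{i,j}\Bigl(1+\frac{L_i^h}{L_j^h}\Bigr),
\]
with $i=1,2$ and $j=3,4$. All exponents are divisible by $h$. By \eqref{lucas} and (b),
\[
\rho_h(f)=\sum_{\{B,B'\}}\ \frac{\prod_{j\in B'}w_j}{\prod_{i\in B}w_i}\prod_{i\in B,\,j\in B'}\Bigl(1+\frac{w_i}{w_j}\Bigr),
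\]
where the sum runs over unordered pairs of disjoint two-element subsets of $\{1,\dots,n/h\}$.

To get $\rho_{2h}(f)$, apply $\rho_2$ to this sum. By (b), only the terms in which $B$ and $B'$ are blocks survive. If $w$ and $w'$ are the common values of the variables in $B$ and in $B'$, such a term is
\[
(w'/w)^2(1+w/w')^4=(w'/w)^2+(w/w')^2 .
\]
The sum of these terms is $\ms_{(1,-1)}$ in the new variables $w^2$.
\end{proof}

\subsection*{8. Proof of Theorem \ref{ring}}
Put
\[
v:=\Tr\gamma_1=\ms_{(1,-1)}-n(n-1)\in F^2R_n .
\]
Substitute $x_i=e^{y_i}$ with $\sum y_i=0$, and let ${\rm ch}_j$ be the homogeneous component of degree $j$. It vanishes on $F^{j+1}R_n$. We have ${\rm ch}_2(v)\neq0$ and ${\rm ch}_3(v)=0$. Since $R_2=\Z[v]$, this proves (i).

Let $n\geqslant3$ from now on, and put $p_a:=\sum x_i^a$. Then ${\rm ch}_3(p_1^2p_{-2})=-n^2\sum y_i^3\neq0$, so $M$ has rank at least $2$. It is finitely generated, because $R_n$ is a finitely generated ring and $(F^1)^4\subseteq F^4$. By Nakayama's lemma, generators of $M$ can be found in
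\[
M/pM=R_n/(\Z+pR_n+F^4R_n).
\]

We begin with some elements of $\cS_N$ whose transfers vanish modulo $p$. The star denotes the involution $x_i\mapsto x_i^{-1}$. Note that $\Tr1=N\equiv0$. The group $\cS_N/\Phi^4$ is spanned by $1$ and
\begin{equation}\label{six}
\gamma_1,\quad\gamma_1^2,\quad\gamma_2,\quad\gamma_1^3,\quad\gamma_1\gamma_2,\quad\gamma_3 .
\end{equation}

\begin{claim}\label{rel}
Let $p=2$. The following elements of $\cS_N$ are congruent modulo $\Phi^4$ to elements whose transfers are divisible by $2$:
\begin{align}
&\gamma_1^2+\gamma_1^3+\gamma_1\gamma_2+\gamma_3,\label{ra}\\
&\gamma_1+\gamma_2+\gamma_3\quad\text{and}\quad\gamma_1^2+\gamma_1^3,\qquad\text{if } N\geqslant4.\label{rb}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{rel}}]
We compute modulo $2$ and $\Phi^4$. From $t_i^*=-t_i+t_i^2-t_i^3+\cdots$ we get
\[
\gamma_1^*\equiv\gamma_1+\gamma_1^2+\gamma_1^3+\gamma_1\gamma_2+\gamma_3,\qquad
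\gamma_2^*\equiv\gamma_2+\gamma_1\gamma_2+\gamma_3 .
\]
As $\Tr\gamma_1^*=\Tr\gamma_1$, this gives \eqref{ra}.

Let $N\geqslant4$ and $\Theta:=\sum_{i\geqslant2}x_i/x_1$. Then $\Theta\equiv1+\gamma_1$ and
\[
\Lambda^2\Theta=\textstyle\binom{N-1}2+(N-2)\gamma_1+\gamma_2\equiv1+\gamma_2 .
\]
Both $\Theta\cdot\Lambda^2\Theta^*$ and $\Theta^*\cdot\Lambda^2\Theta$ have transfer $2\ms_{(1,1,-1,-1)}+(N-2)\ms_{(1,-1)}$, which is divisible by $2$. The first is congruent to $1+\gamma_1+\gamma_2+\gamma_3$, and the second to $1+\gamma_1+\gamma_2+\gamma_3+\gamma_1^2+\gamma_1^3$. This gives \eqref{rb}.
\end{proof}

\begin{claim}\label{levels}
If $p$ is odd, then $M/pM$ is spanned by $\Tr\cS_n$. If $p=2$, it is spanned by $\Tr\cS_n$ and $\ms_{(1,1,-1,-1)}$.
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{levels}}]
Let $1<h<n$ and $N=n/h$. Let $J$ be the image of $\Tr\cS_N$ in $R_N/p$. By (a) and \eqref{levelone}, $\rho_h$ identifies $J$ with the span modulo $p$ of the $\ms_\chi$ of level $h$. Suppose $f\in F^4R_n$ and $\rho_h(f)\in J$. Then, modulo $p$, the element $f$ has no terms of level greater than $h$. So in $M/pM$ its part of level $h$ is a combination of elements of smaller level.

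Let $h\geqslant3$. We show that every element of $J$ has the form $\rho_h(f)$ with $f\in F^4R_n$. By Lemma \ref{lift} this holds for $\Tr\Phi^2$. Modulo $\Tr\Phi^2$, the space $J$ is spanned by $\Tr\gamma_1\equiv\ms_{(1,-1)}$. If $p$ is odd, this element already lies in the image of $\Tr\Phi^2$, because $\gamma_1+\gamma_1^*\in\Phi^2$ has transfer $2\Tr\gamma_1$. If $p=2$, it is supplied by Lemma \ref{four}, applied with $h/2$ in place of $h$.

Let $h=2$. Now Lemma \ref{lift} supplies $\Tr\Phi^3$. Modulo $\Tr\Phi^3$, the space $J$ is spanned by the transfers of $\gamma_1$, $\gamma_1^2$, $\gamma_2$. By Claim \ref{rel}, the second of these is zero, and the third equals the first when $N\geqslant4$. For $N=2$ we have $\gamma_2=0$. The remaining element $\ms_{(1,-1)}$ is $\rho_2(\ms_{(1,1,-1,-1)})$.

The claim follows by descending induction on the level and \eqref{levelone}.
\end{proof}

By \eqref{trphi}, the image of $\Tr\cS_n$ in $M/pM$ is spanned by the transfers of the monomials \eqref{six}. Call an element of $\cS_n$ a {\it relation} if its transfer is zero in $M/pM$. Congruences in $\cS_n$ below are taken modulo $p$ and $\Phi^4$. We have
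\[
v=(n+\gamma_1)(n+\gamma_1^*)-n^2\equiv\gamma_1\gamma_1^*,\qquad\Tr(v\gamma_1)=v^2\in F^4R_n .
\]
Since $v\gamma_1\equiv-\gamma_1^3$, the monomial $\gamma_1^3$ is a relation.

\smallskip
{\it The case of odd $p$.} Put $s_j:=\sum t_i^j$ and $P_a:=p_a/x_1^a\equiv\sum_{j=1}^3\binom ajs_j$. Then $\Tr P_a=p_ap_{-a}=\Tr P_{-a}$, and $\Tr v=nv$. So we have the relations
\[
P_1-P_{-1}\equiv2s_1-s_2+s_3,\qquad v\equiv-s_1^2+s_1s_2,\qquad\gamma_1^3 .
\]
Their terms of lowest weight are $2\gamma_1$, $-\gamma_1^2$, and $\gamma_1^3$. If $n=3$, then $\gamma_3=0$, and two of the monomials \eqref{six} remain. For $n>3$ we need a fourth relation.

If $p\geqslant5$, take
\[
P_2-P_{-2}-2(P_1-P_{-1})\equiv2s_3=2\gamma_1^3-6\gamma_1\gamma_2+6\gamma_3 .
\]
If $p=3$ and $n\geqslant9$, let $\sigma_3$ be the third elementary symmetric function of $x_1,\dots,x_n$. Then
\[
\Lambda:=\sigma_3/x_1^3=\textstyle\binom n3+\binom{n-1}2\gamma_1+(n-2)\gamma_2+\gamma_3\equiv\gamma_1+\gamma_2+\gamma_3 .
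\]
Modulo $3$ we have $\Tr\Lambda=p_{-3}\sigma_3=p_{-1}^3\sigma_3=\Tr(P_{-1}^2\Lambda)$, and $P_{-1}^2\Lambda\equiv\gamma_1^3$. So $\Lambda$ is a relation. It is independent of the first three, which do not involve $\gamma_3$ modulo $3$.

Thus $M$ is generated by two elements. Its rank is at least two, so it is free of rank two. This proves (ii).

\smallskip
{\it The case $p=2$.} Modulo the relations \eqref{ra}, \eqref{rb}, and $\gamma_1^3$ we have
\[
\gamma_1^2=0,\qquad\gamma_1\gamma_2=\gamma_3,\qquad\gamma_2=\gamma_1+\gamma_3 .
\]
By Claim \ref{levels}, $M$ is generated by $v$, $\Tr\gamma_3$, and
\[
g:=\ms_{(1,1,-1,-1)}-\textstyle\binom{n-2}2\ms_{(1,-1)}-g_0,
\]
where the integer $g_0$ is chosen so that $g$ has rank zero.

The form ${\rm ch}_2(\ms_\chi)$ is proportional to $\sum\chi_i^2$ times the number of monomials in $\ms_\chi$. Hence ${\rm ch}_2(g)=0$. By (F2) and Lemma \ref{etale}(i), $(F^2/F^3)\otimes\Z_{(2)}$ is torsion free of rank one, so it is detected by ${\rm ch}_2$. Therefore $g\in F^3\otimes\Z_{(2)}$. Since $g^*=g$, property (F2) gives $2g=0$ in $M$.

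The quotient of $M$ by $g$ has two generators and rank at least two, so it is free. Thus the torsion of $M$ has order at most $2$. Finally, $\theta$ is nonzero and vanishes on symbol algebras by Lemma \ref{theta}. A decomposable invariant is determined by its value on $(a_1,a_2)_n$ over $k(a_1,a_2)$, so $\theta$ is not decomposable. By Lemmas \ref{etale}(iii) and \ref{bgq}, $\bar z(\theta)$ is a nonzero torsion element of $M$. This proves (iii).\quad$\square$

\begin{remark}
Without Lemma \ref{four}, the argument for $n=2^r$ would leave one generator at each of the levels $2,4,\dots,2^{r-1}$. The codimension count in that lemma, $4h-(4h-4)=4$, is just sufficient to remove all but the first.
\end{remark}

\subsection*{9. Proof of Theorem \ref{inv}}
An algebra of degree $n$ is split by an extension of degree dividing $n$. So normalized invariants are killed by $n$, and we may treat one prime $p$ at a time.

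Suppose $n=p^r$. By Lemmas \ref{etale}(iii) and \ref{bgq}, a normalized invariant $u$ with $\bar z(u)=0$ is decomposable. By Theorem \ref{ring}, the image of $\bar z$ has order at most $2$, and is trivial unless $4$ divides $n$. So the decomposable invariants have index at most $2$, and index $1$ unless $4$ divides $n$.

Now let $n=p^rl$ with $l$ prime to $p$. After an extension of degree prime to $p$, every algebra of degree $n$ has the form ${\rm Mat}_l\otimes A'$ with $\deg A'=p^r$. Hence the $p$-primary normalized invariants of $\PGL_n$ embed in those of $\PGL_{p^r}$. The decomposable ones map onto the decomposable ones. The same bound on the index therefore holds for all $n$.

It remains to evaluate $u=u_0+\kappa\cup[A]+\epsilon\theta$, where $\epsilon\in\Z/2$ and the last term is present only if $4$ divides $n$. Let $a_1,\dots,a_4$ be independent variables. The value of $u$ on $(a_1,a_2)_n$ is $u_0+\kappa\cup[(a_1,a_2)_n]$. Its iterated residue along $a_1$ and $a_2$ is, up to sign, the image of $\kappa$ in $K_2(k)/n\cong{\rm Br}(k)[n]$. If this image is zero, then by Lemma \ref{theta} the value of $u$ on $(a_1,a_2)_{n/2}\otimes(a_3,a_4)_2$ has fourfold residue $\epsilon$.

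So the sum in the theorem is direct, and by the bound on the index it is all of $\Inv^4(\PGL_n)$. The same residues show that $u$ is unramified only if $u=u_0$.\quad$\square$

\subsection*{10. Proof of Theorem \ref{strata}}
All fields in this section contain all roots of unity. We say that a group $G$ over such a field has property $(*)$ if, over every extension of that field, all unramified invariants of degree four of $G$ are constant. Fixing one argument at a time, we see that $(*)$ passes to products. By Theorem \ref{inv}, $\PGL_n$ has property $(*)$.

\begin{claim}\label{weil}
For every finite \'etale algebra $K$ over a field $k$, the group $G={\rm Res}_{K/k}\PGL_n$ has property $(*)$.
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{weil}}]
Since $k$ is arbitrary, and in view of the remark on products, it suffices to consider invariants over $k$ when $K$ is a field. Let $d=[K:k]$, and let $u$ be a normalized, $p$-primary, unramified invariant of degree four. We must show $u=0$.

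Let $F'$ be the fixed field of a Sylow $p$-subgroup of the absolute Galois group of a field $F\supseteq k$. The Brauer group of $K\otimes F'$ is $p$-primary. So, as in Section 9, we may assume $n=p^r$ and use the notation of Section 5. Since $G_{\bar k}=\PGL_n^d$, the invariant $u$ vanishes over $\bar k$.

As $G$ is quasi-split, $R(G)$ is the ring of Galois invariants in $R_n^{\otimes d}$. Choose a basis of $F^1R_n=F^2R_n$ and adjoin $1$ to it. Then $R(G)$ is spanned by the orbit sums of tensor products of basis elements. Each basis element other than $1$ is the class of a bounded equivariant complex of vector bundles on a representation, exact outside codimension two. The exterior product of such complexes descends to the field of definition of the corresponding tensor. So an orbit sum of tensors with at least two factors different from $1$ lies in $F^4R(G)$.

It follows that $\cor\colon M\to(F^1R(G)/F^4R(G))\otimes\Z_{(p)}$ is surjective, where $M$ is the module of Theorem \ref{ring} over $K$. Write $\bar z(u)=\cor(y)$. Extending scalars to $\bar k$ and restricting to the first factor, we see that $y$ vanishes over $\bar k$. But $M$ surjects onto the corresponding module over $\bar k$, and the two finitely generated modules are isomorphic by Theorem \ref{ring}. So this surjection is injective, and $y=0$.

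By Lemmas \ref{bgq} and \ref{etale}(iii), $u(A)=\cor(\kappa\cup[A])$ for some $\kappa\in K_2(K)$. Over $F=K(a_1,a_2)$, the algebra $K\otimes F$ has a distinguished factor $F$. Take $A$ to be $(a_1,a_2)_n$ on this factor and split on the others. Then $u(A)=\kappa\cup[(a_1,a_2)_n]$. This class is unramified, so $\kappa\in nK_2(K)$ and $u=0$.
\end{proof}

A torsor under $\PGL_n^d\rtimes S_d$ is an \'etale algebra $K$ of degree $d$ together with an Azumaya algebra $A$ of degree $n$ over $K$. By Claim \ref{weil}, an unramified invariant of degree four of this group does not depend on $A$. It is thus an unramified invariant of $S_d$, and it is constant because ${\mathbf A}^d/S_d$ is rational. So $\PGL_n^d\rtimes S_d$ has property $(*)$.

Let $(l_j,n_j)$ be the distinct pairs occurring in $\tau$, and let the $j$th pair occur $d_j$ times. Taking direct sums of simple modules shows that $Q$ is birational to the quotient of the generically free representation $\bigoplus_j({\rm Mat}_{n_j}^m)^{d_j}$ by the group $\prod_j(\PGL_{n_j}^{d_j}\rtimes S_{d_j})$. This group has property $(*)$, which proves the theorem for $i=4$.

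Finally, let $i<4$ and $u\in H^i_\nr(F(Q)/F)$. Put $F_1:=F(a_1,\dots,a_{4-i})$ with independent variables $a_j$. The class $u\cup(a_1)\cup\dots\cup(a_{4-i})$ lies in $H^4_\nr(F_1(Q)/F_1)=H^4(F_1)$. Taking residues along the $a_j$ gives $u\in H^i(F)$.\quad$\square$

\end{document}
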